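\documentclass{amsart}
\usepackage{amssymb}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}
\title[Blow--up for the wave equation with monotone damping]
{Finite time blow--up for the wave equation with monotone power damping
in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Cauchy problem
$$
\begin{cases}
u_{tt}-\Delta u+|u_t|^{p-1}u_t=0\qquad&\text{in $(0,\infty)\times\R^N$,}\\
u(0,x)=u_0(x),\quad u_t(0,x)=u_1(x)&\text{in $\R^N$,}
\end{cases}
$$
where $u$ is real valued. Lions and Strauss proved in 1965 that it has global
strong solutions for all $N$ and $p>1$. Whether smooth data give smooth
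solutions when $p$ is supercritical has been an open question. The answer is
known to be positive for radial data when $N=3$.

We show that the answer is negative for radial data when $N=4$. For every
sufficiently large $p$ there are smooth, compactly supported, radial data for
which $u_t$ becomes unbounded in finite time. For large odd $p$ this gives
blow--up in every dimension $N\ge4$ and in every domain. The proof rests on a
maximum principle on light cones and on a continuity argument in the data.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{intro}

This paper concerns the regularity of real valued solutions of
\begin{equation}\label{1}
\begin{cases}
u_{tt}-\Delta u+|u_t|^{p-1}u_t=0\qquad&\text{in $(0,\infty)\times\R^N$,}\\
u(0,x)=u_0(x),\quad u_t(0,x)=u_1(x)&\text{in $\R^N$,}
\end{cases}
\end{equation}
where $p>1$ and $u_0,u_1\in C^\infty_c(\R^N)$.

The damping term is monotone, so \eqref{1} generates a contraction semigroup in
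the energy space. Lions and Strauss \cite{LS} proved that, for all $N$ and $p$,
there is a unique global solution whose derivatives of first and second order
stay bounded in $L^2(\R^N)$. Monotonicity is lost when the equation is
differentiated twice, and higher regularity depends on a bound for
$\|u_t\|_\infty$. The equation is invariant under the scaling
\begin{equation}\label{scaling}
u\mapsto\lambda^{\alpha-1}u(\lambda t,\lambda x),\qquad\text{where}\quad
\alpha=\frac1{p-1}.
\end{equation}
Hence the Lions--Strauss estimate is subcritical when $(N-2)p<N$, critical when
$(N-2)p=N$, and supercritical when $(N-2)p>N$.

Global regularity beyond the subcritical range is discussed as an open problem
in \cite{TUY,WY}. Todorova, U\u{g}urlu and Yordanov \cite{TUY} proved it for
radial data in the critical case $N=p=3$. Wakasa and Yordanov \cite{WY}, using
a one--dimensional estimate of Haraux \cite{Haraux}, then removed the
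restriction on the exponent. They showed that, when $N=3$ and $p\ge3$ is any odd
integer, radial data in $C^\infty_c(\R^3)$ give global $C^\infty$ solutions.
The effect of the damping on focusing radial waves is studied in \cite{CR,JMR}.
In particular Joly, M\'etivier and Rauch \cite{JMR} found solutions which are
more regular after a focus than before it.

For the conservative equation $u_{tt}-\Delta u+|u|^{p-1}u=0$, real valued
supercritical blow--up was recently obtained in \cite{CIP,SWZ}. An earlier
result for defocusing systems is in \cite{Tao}. Those equations have no
contraction property, while in \eqref{1} no perturbation can grow in the energy
norm.

Our first aim is to show that the theorem of Wakasa and Yordanov fails in the
next dimension. We set
$$
\mathcal X=\Big\{\varphi\in C^\infty_c(\R^4):\ \varphi\text{ is radial},\quad
|\varphi|\le\tfrac12,\quad\varphi(x)=0\text{ for }|x|\ge\tfrac{99}{100}\Big\},
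$$
and we denote by $T_{\max}$ the lifespan of the classical solution (see
Subsection~\ref{classical}).

\begin{thm}[\bf Radial blow--up in dimension four]\label{theorem1}
There is $p_0$ such that the following holds for $N=4$ and all real $p\ge p_0$.
Let $(\varphi_\theta)_{\theta\in[0,1]}$ be a path in $\mathcal X$, continuous
in $H^8(\R^4)$, such that
$$
\varphi_0\equiv0\qquad\text{and}\qquad
\varphi_1(x)=\tfrac12\quad\text{for }|x|\le\tfrac{98}{100}.
$$
Then, for some $\theta\in(0,1]$, the solution of \eqref{1} with data
$(u_0,u_1)=(0,\varphi_\theta)$ satisfies
\begin{equation}\label{blowup}
T_{\max}\le1\qquad\text{and}\qquad
\limsup_{t\to T_{\max}^-}\|u_t(t)\|_\infty=\infty.
\end{equation}
\end{thm}

\begin{rem}
One can take $\varphi_\theta=\theta\varphi_1$. Since the path is arbitrary, the
data which blow up separate $0$ from $\varphi_1$ in $\mathcal X$. Radial
functions on $\R^4$ satisfy $|x|\,|h(x)|\le C\|\nabla h\|_2$. Hence, by the
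Lions--Strauss estimate, $u_t$ becomes unbounded only near $x=0$. By \cite{WY},
four is the least dimension in which a supercritical odd power can produce radial
blow--up.
\end{rem}

Our second result is a consequence of the first one. It shows that global
regularity fails for a polynomial damping term in all dimensions $N\ge4$.

\begin{thm}[\bf Blow--up in dimensions $\boldsymbol{N\ge4}$]\label{theorem2}
Let $p\ge p_0$ be an odd integer, $N\ge4$, and let $\Omega\subseteq\R^N$ be open
and nonempty. There is $u_1\in C^\infty_c(\Omega)$, with $\|u_1\|_{H^1}$ as
small as we wish, such that the solution of \eqref{1} with data $(0,u_1)$ belongs
to $C^\infty([0,T_{\max})\times\R^N)$, is supported in a fixed compact subset of
$\Omega$ for $t<T_{\max}$, and satisfies \eqref{blowup}.
\end{thm}

In particular, for these $p$ and $N$, problem \eqref{1} is not globally
well--posed in $H^k\times H^{k-1}$ for any $k>1+N/2$. The same solutions show
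loss of regularity for the initial--boundary value problem in $\Omega$, under any
local homogeneous boundary condition.

\begin{rem}
We do not compute $p_0$, and we do not describe the profile of the singularity.
Our results say nothing on supercritical exponents below $p_0$, or on nonradial
solutions when $N=3$.
\end{rem}

The following picture is not used in the proofs, but it may help in reading them.
For large $p$ the damping acts as a constraint $|u_t|\le1$. When a ball on which
$u_t=1$ shrinks to a point, it leaves a corner in the incoming wave. For $N=4$
focusing amplifies this corner enough to create a smaller ball on which $u_t=-1$,
and the process repeats. This resembles the fast switching of relay systems, see
\cite{JRA}. For finite $p$ the level of the constraint at scale $r$ is of order
$r^{-\alpha}$, so the amplitude grows as the scale decreases.

The proof does not follow these oscillations. After a normalization we consider
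the maximum of $|x|^\alpha|u_t|$ on the cone $t+|x|=1$. We show that, if the
solution is classical up to this cone, the maximum cannot lie in a certain
interval slightly below $1$. It is below this interval for $\varphi_0$ and it
would be above it for $\varphi_1$. Hence the solutions along the path cannot all
be classical.

Pointwise estimates along characteristics were used for \eqref{1} in
\cite{Haraux,JMR,WY}. Writing a radial wave equation through averages on null
cones is familiar from the work of Christodoulou \cite{Chr}.

Section~\ref{section2} fixes the notation and rewrites the equation on incoming
cones. Section~\ref{section3} contains the maximum principle. In
Section~\ref{section4} we state the result on the forbidden interval and give the
first estimates for it, and in Section~\ref{section5} we prove it.
Theorems~\ref{theorem1} and \ref{theorem2} are proved in Section~\ref{section6}.
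An elementary asymptotic expansion is left to Appendix~\ref{appendixA}.

\section{Background and preliminary results}\label{section2}

\subsection{Notation}
We write $a^\pm=\max\{\pm a,0\}$. The letters $C,c,C_1,c_1,\dots$ denote positive
absolute constants. They do not depend on $p$, on the datum, or on the scale
$\tau$ introduced below. The same holds for the constants implicit in $O(\cdot)$
and $\asymp$. Throughout, $p$ is larger than an absolute constant, which is
increased finitely many times. We set
$$
\eps=\frac1{100},\quad\delta=p^{-1/2},\quad\kappa=\frac{p^{-1/3}}{\log p},\quad
\nu=p^{-1/6}(\log p)^{1/2},\quad\eta=p^{-10},
$$
so that
\begin{equation}\label{param}
p^{-1}\kappa^{-3/2}=\nu^3,\quad\delta\le\nu^3,\quad\kappa^{1/2}\le\nu,\quad
\kappa=o(\delta^{2/3}),\quad\nu=o(p^{-1/7})
\end{equation}
as $p\to\infty$. For $r>0$ and a function $h$ of $r$ we also set
$$
\omega(r)=r^{-\alpha},\qquad
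\overline h(r)=\frac32\,r^{-3/2}\int_0^rh(\rho)\rho^{1/2}\,d\rho.
$$
Then $\omega\le\overline\omega\le(1+\alpha)\omega$, and
$\omega=1+O(p^{-1}\log p)$ on $[1/p,p]$.

\subsection{Classical solutions}\label{classical}
We use the standard local theory, which follows from the energy inequality and
Moser's estimates (see \cite[Chapter~6]{Hormander}). Let $k>N/2+1$ be an integer,
and let $p$ be an odd integer or $p\ge k+2$. For data in $H^{k+1}\times H^k$
problem \eqref{1} has a unique maximal solution with
$(u,u_t)\in C([0,T_{\max});H^{k+1}\times H^k)$. It has the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $T_{\max}<\infty$ then
$\limsup_{t\to T_{\max}^-}\|u_t(t)\|_\infty=\infty$. In particular $T_{\max}$
does not depend on $k$.
\item On compact subintervals of $[0,T_{\max})$ the solution depends
continuously on the data.
\item Two $C^2$ solutions with the same data on a ball coincide in the cone of
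determinacy of that ball.
\end{enumerate}
When $N=4$ we take $k=8$, so that solutions are of class $C^5$ in $(t,x)$.

Multiplying $u$ by $(p/3)^\alpha$, a factor which tends to $1$ as $p\to\infty$,
we bring the equation to the form
\begin{equation}\label{2}
u_{tt}-\Delta u+g(u_t)=0,\qquad g(v)=\frac3p|v|^{p-1}v.
\end{equation}
Since $\omega^{p-1}=1/r$, elementary calculus gives
\begin{alignat}{2}
\label{g1}&3v-rg(v)\le(3-\alpha)\omega\qquad&&\text{if }v\ge0,\\
\label{g2}&|g(v)|\le\frac{6\,\omega}{pr}&&\text{if }|v|\le(1+\alpha/2)\omega,\\
\label{g3}&|g^{(j)}(v)|\le\eta^2r^{-1}\omega^{1-j},\ \ j=0,1,2,\qquad
&&\text{if }|v|\le(1-p^{-2/3})\omega.
\end{alignat}
In \eqref{g1} the left--hand side is largest at $v=\omega$, and $\alpha\le3/p$.

From now until the end of Section~\ref{section5}, $u$ is a radial $C^5$ solution
of \eqref{2} in $[0,1]\times\R^4$ such that
\begin{equation}\label{data}
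u(0)=0,\qquad u_t(0)=\varphi,\qquad|\varphi|\le\tfrac35,\qquad
\varphi(x)=0\ \text{ for }|x|\ge1-\eps.
\end{equation}
These assumptions are preserved when $u$ is replaced by $-u$.

\subsection{The equation on incoming cones}
We use the coordinates $r=|x|$ and $s=1-t-r$ in the triangle
$\mathcal T=\{s\ge0,\ r\ge0,\ s+r\le1\}$. The lines $s=\text{const.}$ are the
incoming cones, and $s$ increases towards the past. From now on $\partial_r$ is
taken at fixed $s$, and integrals in $r$ or $\rho$ are taken along a cone. We set
$$
v=u_t,\qquad w=u_t-\frac x{|x|}\cdot\nabla u,\qquad
L=\partial_s-\frac12\partial_r,\qquad\xi=r+\frac s2.
$$
Thus $v=-\partial_su$ and $w=-\partial_ru$. The operator $L$ is the derivative
with respect to $s$ along the outgoing rays $\xi=\text{const.}$

By finite speed of propagation $u=0$ when $\xi\ge1-\eps/2$. Hence we can extend
$u$ by zero, as a solution, to
$\mathcal D=\mathcal T\cup\big([0,\eps]\times[0,\infty)\big)$. In $\mathcal D$
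equation \eqref{2} reads
\begin{equation}\label{system}
w_s=v_r,\qquad2Lw=(2v-w)_r=g(v)-\frac3r(v-w).
\end{equation}
We introduce
$$
f=r^{3/2}g(v),\qquad H=\int_0^rf\,d\rho,\qquad X=2L(r^{3/2}v)-\frac12f.
$$

\begin{lem}\label{identities}
In $\mathcal D$ we have
\begin{align}
\label{main}2v&=w+\overline w+r^{-3/2}H,\\
\label{X}X_r&=Lf-\tfrac34r^{-1/2}v,\\
\label{LH1}LH&=\int_0^rLf\,d\rho=X+\frac34\int_0^rv\rho^{-1/2}d\rho\\
\label{LH2}&=X-\frac38r^{1/2}(2v-w)+\frac{15}{16}\int_0^rw\rho^{-1/2}d\rho
+\frac38\int_0^r\frac f\rho\,d\rho.
\end{align}
\end{lem}

\begin{proof}
By \eqref{system},
$$
\big(r^{3/2}(2v-w)\big)_r=\tfrac32r^{1/2}w+f,\qquad
\big(r^{1/2}(2v-w)\big)_r=r^{-1/2}\big(\tfrac52w-2v\big)+f/r.
$$
The first formula gives \eqref{main}. Differentiating \eqref{2} in time we find
that $\psi=r^{3/2}v$ solves
$2\partial_rL\psi+\frac34r^{-2}\psi=f_s=Lf+\frac12f_r$, which is \eqref{X}. Since
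$L$ commutes with $\partial_r$, and $X=LH=0$ at $r=0$, we get \eqref{LH1}. The
second formula above then gives \eqref{LH2}.
\end{proof}

\section{A maximum principle on light cones}\label{section3}

\begin{lem}\label{maxprinciple}
In $\mathcal D$ we have $|w|\le\omega$ and $|v|\le3\omega$.
\end{lem}

\begin{proof}
By symmetry it is enough to prove the upper bounds in $\mathcal T$. Suppose that
the maximum $M$ of $r^\alpha w$ is larger than $1$, and let it be attained at
$(s_*,r_*)$. On $t=0$ we have $v=w=\varphi$, so $0<r_*<1-s_*$. At $(s_*,r_*)$ we
then have $w_s\le0$ and $w_r=-\alpha w/r$. Writing $v_*=v(s_*,r_*)$ and
$W=M\omega$, we get from \eqref{system}
\begin{equation}\label{contact}
r_*g(v_*)-3v_*+(3-\alpha)W(r_*)\le0.
\end{equation}
By \eqref{g1} this forces $v_*<0$. Then $r_*|g(v_*)|\ge3|v_*|$, and so $v_*<-1$.

On the cone $s=s_*$ put $V=v+(W-w)/2$. Since $w\le W$ we have $v\le V$ and
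$v-w\ge V-W$. Hence, by \eqref{system},
$$
2rV_r\le rg(V)-3V+(3-\alpha)W,\qquad V(r_*)=v_*.
$$
When $V$ is replaced by the constant $v_*$, the right--hand side is decreasing in
$r$, and by \eqref{contact} it is nonpositive for $r\ge r_*$. The comparison
principle for ordinary differential equations gives $v\le V\le v_*<-1$ on
$[r_*,1-s_*]$. At $r=1-s_*$ this contradicts \eqref{data}. Thus $|w|\le\omega$.

Next, wherever $2v-w>5\omega$ we have $v>2\omega\ge2|w|$, and therefore
$$
r(2v-w)_r\ge\Big(\frac3p\,2^{p-1}-\frac92\Big)v>0.
$$
As $\omega$ is decreasing, the inequality $2v-w>5\omega$ would persist along the
cone up to $t=0$, where it is false. Hence $2v\le5\omega+w\le6\omega$.
\end{proof}

We shall measure the distance from the upper threshold by
$$
d=\omega-w\in[0,2\omega]\qquad\text{and}\qquad z=\omega-v.
$$
The next lemma shows that on each cone $f$ has essentially one sign.

\begin{lem}\label{nocancel}
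In $\mathcal D$ we have
\begin{gather}
\label{onesign}\int_0^rf^\pm\,d\rho\le H^\pm+\frac Cp\,r^{3/2}\omega,\\
\label{fbound}\int_0^r|f|\,d\rho\le Cr^{3/2}\omega,\qquad
\int_0^r\frac{|f|}\rho\,d\rho\le Cr^{1/2}\omega,\\
\label{zminus}\int_0^rz^-\rho^{1/2}d\rho\le C\,\frac{\log p}p\,r^{3/2}\omega.
\end{gather}
Moreover, for any $\zeta\ge\delta$ and at any point of $\mathcal D$,
\begin{equation}\label{interp}
\overline d\le\zeta\omega\qquad\text{implies}\qquad
\int_0^rd\,\rho^{-1/2}d\rho\le C\zeta^{1/3}r^{1/2}\omega.
\end{equation}
\end{lem}

\begin{proof}
Where $vH\le0$, \eqref{main} gives $|v|\le(1+\alpha/2)\omega$, so
$|f|\le6r^{1/2}\omega/p$ by \eqref{g2}. Hence, for almost all $r$,
$$
f^--\partial_r(H^-)=f^-\mathbf 1_{\{H\ge0\}}+f^+\mathbf 1_{\{H<0\}}
\le\frac6p\,r^{1/2}\omega.
$$
This gives \eqref{onesign} for $f^-$, and the other sign is symmetric. By
\eqref{main} and Lemma~\ref{maxprinciple} we have $|H|\le Cr^{3/2}\omega$. This
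yields the first bound in \eqref{fbound}, and the second follows by summing over
dyadic intervals.

If $v\ge p^{2\alpha}\omega$ then $rg(v)\ge3pv$. Hence
$z^-\le(p^{2\alpha}-1)\omega+r|g(v)|/p$ everywhere, and \eqref{zminus} follows
from \eqref{fbound}.

Finally, \eqref{interp} is trivial when $\zeta\ge1$. When $\zeta<1$ we split the
integral at $\zeta^{2/3}r$. We use $d\le2\omega$ on the inner part and the
assumption on the outer part, noting that $\zeta^{-\alpha}\le2$.
\end{proof}

\section{Transparent cones: statement and first estimates}\label{section4}

\begin{definition}
The cone $s=0$ is called \emph{transparent} if
\begin{equation}\label{transparent}
|v(0,r)|\le(1-\delta)\,\omega(r)\qquad\text{for all }r>0.
\end{equation}
\end{definition}

The main step of the paper is that transparency improves itself.

\begin{prop}[\bf Forbidden interval]\label{barrier}
If the cone $s=0$ is transparent, then $|v(0,r)|\le(1-\frac32\delta)\omega(r)$
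for all $r>0$.
\end{prop}

We assume \eqref{transparent} in this section and in the next one. We first show
that the damping is negligible in the sector
$$
\mathcal F=\{(s,r):\ 0\le s\le\eps,\ r\ge0,\ s\le\kappa\xi\}.
$$

\begin{lem}\label{farfield}
In $\mathcal F$ we have, for $j=0,1,2$,
$$
|L^jv|\le Cr^{-j}\omega\qquad\text{and}\qquad|L^jf|\le\eta\,r^{1/2-j}\omega.
$$
\end{lem}

\begin{proof}
For $s_0\in[0,\eps]$ let $N_j(s_0)$ be the maximum of $r^{j+\alpha}|L^jv|$ on
$\mathcal F\cap\{s\le s_0\}$. These numbers are finite and continuous in $s_0$.
If $N_0\le1-\delta/2$, then \eqref{g3} gives on this set
\begin{equation}\label{Lf}
\begin{gathered}
|f|\le\eta^2r^{1/2}\omega,\qquad|Lf|\le C\eta^2(1+N_1)r^{-1/2}\omega,\\
|L^2f|\le C\eta^2(1+N_1^2+N_2)r^{-3/2}\omega.
\end{gathered}
\end{equation}

\noindent{\bf Step 1: the cone $\boldsymbol{s=0}$.}
We rewrite \eqref{LH1} as
\begin{equation}\label{Lv}
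2r^{3/2}Lv=\frac34\int_0^r\big(v(r)-v(\rho)\big)\rho^{-1/2}d\rho
+\frac12f+\int_0^rLf\,d\rho.
\end{equation}
By \eqref{transparent} and \eqref{Lf} this gives
$2N_1(0)\le3+C\alpha+C\eta^2(1+N_1(0))$, so $N_1(0)\le2$.

We need a better one--sided bound. Fix $r$ and write $v(0,r)=(1-\zeta)\omega(r)$,
where $\delta\le\zeta\le2$. By \eqref{main},
$$
\overline d=\overline\omega+w-2v+r^{-3/2}H\le3\zeta\omega\qquad\text{at }(0,r).
$$
Again by \eqref{main}, for $\rho\le r$,
$$
v(r)-v(\rho)\le z(\rho)\le\tfrac12\big(d+\overline d+\eta\,\omega\big)(\rho).
$$
By Fubini's theorem
$\int_0^r\overline d\rho^{-1/2}d\rho\le\frac32\int_0^rd\rho^{-1/2}d\rho$. Hence
\eqref{interp} and \eqref{Lv} yield
\begin{equation}\label{onesided}
Lv(0,r)\le C\zeta^{1/3}r^{-1}\omega(r).
\end{equation}

\noindent{\bf Step 2: continuation in $\boldsymbol s$.}
Suppose that $N_0(s_0)\le1-\delta/2$ and $N_1(s_0)\le3$. The set $\mathcal F$ is
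invariant when $r$ is increased, and $X$ vanishes for large $r$. Thus, by
\eqref{X},
$$
2r^{3/2}L^2v+O(r^{-1/2}\omega)=LX
=-\int_r^\infty\Big(L^2f-\frac34L(\rho^{-1/2}v)\Big)d\rho
$$
in $\mathcal F\cap\{s\le s_0\}$. By \eqref{Lf} we get $N_2\le C+C\eta^2N_2$, that
is $N_2(s_0)\le C$.

We now integrate along the ray through $(0,\xi)$. On it $s\le\kappa\xi$ and
$(1-\kappa/2)\xi\le r\le\xi$, so $N_1(s_0)\le2+C\kappa<3$. If
$v(0,\xi)=(1-\zeta)\omega(\xi)$, then Taylor's formula, \eqref{onesided} and
\eqref{param} give
$$
v\le\big(1-\zeta+C\kappa\zeta^{1/3}+C\kappa^2\big)\omega(\xi)
\le\big(1-\tfrac34\delta\big)\omega(r)
$$
along the ray. The same holds for $-v$, so $N_0(s_0)\le1-\frac34\delta$. Both
assumptions have been strictly improved. By continuity they hold for $s_0=\eps$,
and the lemma follows from \eqref{Lf}.
\end{proof}

We now look at the solution at a given scale $\tau\in(0,\eps/2]$. By working
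\emph{at scale $\tau$} we mean that $v$ and $w$ are replaced by
$\tau^\alpha v(\tau s,\tau r)$ and $\tau^\alpha w(\tau s,\tau r)$, and that
$f,H,X,d,z$ are formed from the new functions. By \eqref{scaling}, the equations
\eqref{system} and Lemmas~\ref{identities}--\ref{farfield} remain valid for
$0\le s\le2$. At scale $\tau$ we set
$$
R=R(s)=\frac2\kappa-\frac s2,\qquad\Lambda(s)=H(s,R(s)),\qquad0\le s\le2.
$$
The curve $r=R(s)$ is an outgoing ray on which Lemma~\ref{farfield} applies. By
\eqref{onesign} and \eqref{param},
\begin{equation}\label{onesignR}
\int_0^Rf^\pm\,dr\le\Lambda^\pm+C\nu^3.
\end{equation}

\begin{lem}\label{Lambda}
At any scale $\tau\in(0,\eps/2]$, for $0\le s\le2$ and $1\le r_1\le1/\kappa$,
\begin{equation}\label{Lambdaprime}
\Lambda'(s)=\frac{15}{16}\int_0^{r_1}\frac{d(0,r)-d(s,r)}{r^{1/2}}\,dr
+\frac38\int_0^R\frac fr\,dr+\frac{15}{16}\int_0^sq(s')\,ds'+O(\nu),
\end{equation}
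where $q(s)=\frac12\int_{r_1}^Rvr^{-3/2}dr-r_1^{-1/2}v(s,r_1)$. Moreover
\begin{equation}\label{C1}
\int_0^R|f|\,dr\le C_1.
\end{equation}
\end{lem}

\begin{proof}
We have $\Lambda'=LH$ on the ray $r=R(s)$, and we subtract from \eqref{LH2} its
value at $s=0$. By Lemma~\ref{farfield}, at $s=0$ the quantities $\Lambda$,
$\Lambda'$ and $\int_0^R|f|r^{-1}dr$ are $O(\eta\kappa^{-3/2})$. By the same
lemma and \eqref{system},
$$
\Big|L\Big(X-\frac38r^{1/2}(2v-w)\Big)\Big|\le CR^{-1/2}\le C\nu
$$
on the ray. Finally, since $w_s=v_r$,
$$
\frac d{ds}\int_{r_1}^{R(s)}wr^{-1/2}dr=q(s)+O(R^{-1/2}).
$$
This proves \eqref{Lambdaprime}. We now take $r_1=1$. Then
Lemma~\ref{maxprinciple}, \eqref{fbound} and \eqref{onesignR} give
$|\Lambda'|\le C+|\Lambda|$. By Gronwall's lemma $|\Lambda|\le C$, and \eqref{C1}
follows from \eqref{onesignR}.
\end{proof}

\section{Transparent cones: proof of Proposition~\ref{barrier}}\label{section5}

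By \eqref{main} we have to bound $\overline d(0,r)$ from below. We first do so
for another mean of $d$, adapted to the fundamental solution of the wave equation
in $\R^4$. Let
$$
K(y)=\frac3{32}\Big(\frac{y^3}{(1+y)^{5/2}}-y^{1/2}+\frac52y^{-1/2}\Big),
\qquad y>0.
$$
We have $K(y)=\frac3{32}y^{1/2}h(1/y)$, where
$h(x)=(1+x)^{-5/2}-1+\frac52x\asymp x^2/(1+x)$. Hence
$$
K(y)\asymp y^{-1/2}(1+y)^{-1}\qquad\text{and}\qquad|yK'(y)|\le CK(y).
$$
A direct integration gives $\int_0^\infty K=1$. For $0<\tau\le1$ we set, in the
original variables,
$$
\phi(\tau)=\tau^\alpha\int_0^\infty K(y)\,d(0,\tau y/2)\,dy,\qquad
\mu(\tau)=\phi(\tau)+\nu.
$$
We also set $k_p=\int_0^\infty K(y)(y/2)^{-\alpha}dy$. Then $k_p\to1$ as
$p\to\infty$, $0\le\phi\le2k_p$, $\mu\le3$, and
\begin{equation}\label{phiequiv}
\phi(\tau)\asymp\tau^{1/2+\alpha}\int_0^\infty
\frac{d(0,r)}{r^{1/2}(\tau+r)}\,dr.
\end{equation}
Finally, for $0<\tau\le\eps/2$, we define
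$$
n(\tau)=\int_0^1\!\!\int_0^{R(s)}f^-\min\{1,r^{3/2}\}\,dr\,ds,
\qquad\text{computed at scale }\tau.
$$

\subsection{A differential inequality}
The next lemma says that, up to small errors, only the negative part of the
damping can make $\phi$ smaller as the scale decreases.

\begin{lem}\label{diffineq}
For $0<\tau\le1$ we have
$$
\tau\phi'(\tau)\le-\alpha\big(k_p-\phi(\tau)\big)+p^{-2}+C\tau
+C\!\!\sum_{j\ge0,\ 2^j\tau\le\eps/2}\!\!2^{-j}n(2^j\tau).
$$
\end{lem}

\begin{proof}
Let $b(\tau)=\int_0^\infty K(y)w(0,\tau y/2)\,dy$. Then
$\phi=k_p-\tau^\alpha b$, so
\begin{equation}\label{phib}
\tau\phi'=-\alpha(k_p-\phi)-\tau^{1+\alpha}b'.
\end{equation}
Since $\tau b'=-\int_0^\infty(K+yK')w(0,\tau y/2)\,dy$, we have
$|b'|\le C\tau^{-1-\alpha}$.

\noindent{\bf Step 1: Green's formula.}
The function
$$
E=\big((1+\tau-t)^2-|x|^2\big)^{-3/2}=(\tau+s)^{-3/2}(\tau+2\xi)^{-3/2}
$$
is a smooth solution of the free wave equation in the cone $t+|x|\le1$ of
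$\R^{1+4}$. Green's formula for $u$ and $E$ gives
\begin{equation}\label{Green}
\int_0^1r^3(Ew+uE_r)\Big|_{s=0}dr=\int_0^1r^3\varphi E\Big|_{t=0}dr
-\iint_{\mathcal T}r^{3/2}fE\,dr\,ds.
\end{equation}
On $s=0$ we have $u=\int_r^1w\,d\rho$. Hence the left--hand side equals
$\int_0^1w(0,r)M(2r/\tau)\,dr$, where
$$
M(2r/\tau)=r^3E+\int_0^r\rho^3E_\rho\,d\rho,\qquad
M'(y)=\frac38\,y^2(1+y)^{-5/2}.
$$
Its derivative with respect to $\tau$ is
$$
-\frac3{16}\int_0^\infty\frac{y^3}{(1+y)^{5/2}}\,w(0,\tau y/2)\,dy.
$$
As $w(0,\cdot)$ has compact support, this differs from $-2b(\tau)$ by a linear
combination of $\tau^{-3/2}$ and $\tau^{-1/2}$. Since $\varphi$ vanishes for
$r\ge1-\eps$, the first term on the right of \eqref{Green} has bounded second
derivative in $\tau$. Differentiating \eqref{Green} twice we thus get
\begin{equation}\label{bprime}
b'(\tau)=\frac12\iint_{\mathcal T}r^{3/2}fE_{\tau\tau}\,dr\,ds
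+\beta_1\tau^{-5/2}+\beta_2\tau^{-3/2}+O(1),
\end{equation}
with $\beta_1,\beta_2$ independent of $\tau$.

\noindent{\bf Step 2: splitting the integral.}
By Lemma~\ref{appendixlemma} in Appendix~\ref{appendixA}, the integral over
$\mathcal T\cap\mathcal F$ is another linear combination of $\tau^{-5/2}$ and
$\tau^{-3/2}$, up to an error at most $p^{-2}\tau^{-1-\alpha}$.

Let $P(\tau)$ be the integral over $\mathcal T\setminus\mathcal F$. Since
$\tau+2\xi=\tau+s+2r$, we have
\begin{equation}\label{kernel}
0\le r^{3/2}E_{\tau\tau}\le C(\tau+s)^{-7/2}
\min\Big\{1,\Big(\frac r{\tau+s}\Big)^{3/2}\Big\}.
\end{equation}
Put $\tau_j=2^j\tau$. For those $j\ge0$ with $\tau_j\le\eps/2$ consider the part
of $\mathcal T\setminus\mathcal F$ where $s\le\tau$ if $j=0$, and where
$\tau_{j-1}<s\le\tau_j$ if $j\ge1$. There $\tau+s\asymp\tau_j$ and
$\xi\le\tau_j/\kappa$. Passing to scale $\tau_j$ and using \eqref{kernel} and
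\eqref{C1}, we see that the contribution of this part to $P$ lies between
$-C\tau_j^{-1-\alpha}n(\tau_j)$ and $C\tau_j^{-1-\alpha}$, and that
$n(\tau_j)\le C_1$. In the rest of $\mathcal T\setminus\mathcal F$ we have
$\tau+s\ge\eps/4$, so by \eqref{fbound} its contribution is $O(1)$. Therefore
\begin{equation}\label{P}
|P|\le C\tau^{-1-\alpha}\qquad\text{and}\qquad
\tau^{1+\alpha}P\ge-C\tau-C\sum_j2^{-j}n(\tau_j).
\end{equation}

Both $b'$ and $P$ are $O(\tau^{-1-\alpha})$ as $\tau\to0$, and $1+\alpha<3/2$.
Hence the terms in $\tau^{-5/2}$ and $\tau^{-3/2}$ in \eqref{bprime} cancel
exactly, and
$$
\big|b'-\tfrac12P\big|\le C+p^{-2}\tau^{-1-\alpha}.
$$
The lemma follows from \eqref{phib} and \eqref{P}.
\end{proof}

\subsection{The negative part of the damping}
We next show that, when $w$ is on average close to the upper threshold, $v$ can
reach the lower threshold only on a very small set.

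\begin{lem}\label{negative}
For $0<\tau\le\eps/2$ we have $n(\tau)\le C\mu(\tau)^7$.
\end{lem}

\begin{proof}
We work at scale $\tau$, with $0\le s\le2$, and write $\mu=\mu(\tau)$. By
\eqref{C1} we may assume $\mu\le\mu_0$, where $\mu_0$ is a small absolute
constant. No other constant below depends on $\mu_0$. By \eqref{phiequiv}, for
each fixed $\ell\ge1$,
\begin{equation}\label{dsmall}
\int_0^\ell d(0,r)r^{-1/2}dr\le C(\ell)\,\mu.
\end{equation}
We introduce two functions, both nondecreasing in $r$:
$$
m(s,r)=\int_0^rf^-d\rho\ge-H(s,r),\qquad I(s,r)=r^{3/2}\,\overline d(s,r).
$$
Since $w_s=v_r$ and $|v|\le3\omega$,
\begin{equation}\label{Is}
|I_s|=\frac32\Big|r^{1/2}v-\frac12\int_0^rv\rho^{-1/2}d\rho\Big|
\le10\,r^{1/2}\omega.
\end{equation}
With this notation \eqref{main} reads
\begin{equation}\label{mainI}
2v=w+\overline\omega+r^{-3/2}(H-I).
\end{equation}
Let $a(s)$ be the largest $r\le R(s)$ at which $v\le-(1-p^{-2/3})\omega$, and let
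$a(s)=0$ if there is none. By \eqref{g3},
\begin{equation}\label{outside}
\int_{a(s)}^{R(s)}f^-dr\le p^{-2}.
\end{equation}

\noindent{\bf Step 1: $\boldsymbol{a(s)}$ is bounded.}
Fix an absolute constant $r_0\ge1$ with $r_0^{3/2}-20r_0^{1/2}\ge C_1+1$. The
function $J=r^{3/2}(\overline\omega+\overline w)=2r^{3/2}\overline\omega-I$ is
nondecreasing in $r$, since $w\ge-\omega$. By \eqref{dsmall} we have
$J(0,r_0)\ge r_0^{3/2}$ if $\mu_0$ is small. By \eqref{Is} and \eqref{C1} it
follows that $J+H\ge1$ for $r_0\le r\le R$. There $\omega\le1$, so \eqref{main}
gives
$$
2v\ge-\omega-\overline\omega+r^{-3/2}\ge-(2+\alpha-R^{-3/2})\,\omega
>-2(1-p^{-2/3})\,\omega.
$$
Hence $a(s)\le r_0$.

\noindent{\bf Step 2: averages in $\boldsymbol s$.}
By \eqref{main} we have $2z\ge-\alpha\omega-r^{-3/2}H$. Together with
\eqref{onesign} this gives
\begin{equation}\label{mz}
m\le r^{3/2}\big(2z^++C\omega/p\big).
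\end{equation}
We multiply \eqref{mz} by $r^{1/2}$ and integrate over $[r_0,4r_0]$. Using also
\eqref{outside} and Step~1 we get
\begin{equation}\label{absorb}
\int_0^{4r_0+1}r^{3/2}f^-dr\le r_0^{3/2}m(s,r_0)+Cp^{-2}
\le\int_0^{4r_0}r^2z^+dr+\frac Cp.
\end{equation}
On the other hand, by \eqref{system},
$$
-2L(r^3d)=r^2\big(3z+rg(v)-\alpha\omega\big)
\ge3r^2z^+-r^{3/2}f^--\alpha r^2\omega,
$$
where we used \eqref{g1} at the points where $z<0$. We integrate this inequality
over $\{0\le s\le2,\ \xi\le4r_0+1\}$. Since $d\ge0$, \eqref{dsmall} and
\eqref{absorb} give
$$
\int_0^2\!\!\int_0^{4r_0}r^2z^+\,dr\,ds\le C\mu.
$$
We can therefore fix $r_1\in[2r_0,4r_0]$ such that
\begin{equation}\label{r1}
\int_0^2z^+(s,r_1)\,ds\le C\mu.
\end{equation}
Since $w_s=v_r$, for $r\le r_1$ we have
$$
\int_0^2\big(v(s,r_1)-v(s,r)\big)ds
=\int_r^{r_1}\big(d(0,\rho)-d(2,\rho)\big)d\rho\le C\mu.
$$
Hence $\int_0^2z(s,r)\,ds\le C\mu$ for $1/p\le r\le r_1$. We now average
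\eqref{mz} over $[r,2r]$, write $z^+=z+z^-$ and use \eqref{zminus}. We obtain
\begin{equation}\label{average}
\int_0^2m(s,r)\,ds\le C\mu\,r^{3/2}\qquad\text{for }1/p\le r\le r_0.
\end{equation}

\noindent{\bf Step 3: an inequality for $\boldsymbol\Lambda$.}
We use \eqref{Lambdaprime} with the radius $r_1$ just chosen. Since
$v\le\omega+z^-$, by \eqref{zminus} we have $q(s)\le z^+(s,r_1)+Cp^{-1}\log p$.
Hence $\int_0^sq\le C\mu$ by \eqref{r1}. Splitting the next integral at
$(\Lambda^++\nu^3)^{2/3}$, and using \eqref{fbound} and \eqref{onesignR}, we get
$$
\int_0^R\frac{f^+}r\,dr\le C(\Lambda^++\nu^3)^{1/3}.
$$
Recalling \eqref{dsmall} we conclude that
\begin{equation}\label{Lienard}
\Lambda'(s)\le-\frac38\cdot\frac{I(s,r)+m(s,r)}r+C\Lambda^+(s)^{1/3}+C\mu
\qquad\text{for all }0<r\le r_0.
\end{equation}
We also record two facts which hold at $r=a=a(s)$ when $a>0$. They follow from
\eqref{mainI} and \eqref{main} respectively, using $w\ge-\omega$ and $a\le r_0$:
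\begin{equation}\label{ata}
I+m\ge I-H\ge a^{3/2},\qquad
H\le(\alpha+2p^{-2/3})\,a^{3/2}\omega(a)\le\nu^3.
\end{equation}

\noindent{\bf Step 4: a lower bound for $\boldsymbol\Lambda$.}
We claim that
\begin{equation}\label{lower}
\Lambda(s)>-C_2\mu^3\qquad\text{for }0\le s\le3/2.
\end{equation}
Suppose first that $\Lambda(s)\le-\mu^3$. By \eqref{fbound} and \eqref{outside}
we have $|\Lambda|\le Ca^{3/2}\omega(a)+p^{-2}$. As $|\Lambda|\ge\nu^3$, this
gives $a\ge1/p$ and then $a\ge c|\Lambda|^{2/3}$. By \eqref{Lienard} and
\eqref{ata},
$$
\Lambda'(s)\le-c|\Lambda(s)|^{1/3}+C\mu.
$$
Let $C_2$ be large and suppose that $\Lambda(s_0)\le-C_2\mu^3$ for some
$s_0\le3/2$. Then $\Lambda'\le-c|\Lambda|^{1/3}$ on all of $[s_0,2]$, so
$\Lambda\le-c$ on $[7/4,2]$. Since $-\Lambda(s)\le m(s,r_0)+p^{-2}$, this
contradicts \eqref{average} when $\mu_0$ is small. The claim is proved.

\noindent{\bf Step 5: $\boldsymbol{a(s)\le C_3\mu^2}$ for
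$\boldsymbol{0\le s\le1}$.}
Suppose that $a=a(s_0)>C_3\mu^2$ for some $s_0\le1$, where $C_3$ is large. By
\eqref{onesignR} and \eqref{lower} we have $m(s_0,a)\le C\mu^3$. Hence, by
\eqref{ata},
$$
I(s_0,a)\ge\tfrac12a^{3/2}\qquad\text{and}\qquad H(s_0,a)\le\nu^3.
$$
We move outwards from $r=a$ along the cone $s=s_0$. As long as $H\le I$,
\eqref{mainI} and \eqref{g2} give $f\le6r^{1/2}\omega/p$, and therefore
$H\le C\nu^3<\frac12a^{3/2}\le I$. Thus these bounds persist up to $r=R$, and
$\Lambda(s_0)\le C\mu^3$.

By \eqref{Is} there is $c_1>0$ such that $I(s,a)\ge\frac14a^{3/2}$ for
$s\in[s_0,s_0+c_1a]\subset[0,3/2]$. On this interval \eqref{Lienard} gives
$$
\Lambda'\le-\tfrac3{32}a^{1/2}+C(\Lambda^+)^{1/3}+C\mu.
$$
Since $\Lambda(s_0)\le C\mu^3$ and $a^{1/2}>C_3^{1/2}\mu$, for large $C_3$ we
have $\Lambda'\le-\frac1{16}a^{1/2}$ on the whole interval. Hence
$$
\Lambda(s_0+c_1a)\le C\mu^3-\tfrac{c_1}{16}a^{3/2}<-C_2\mu^3,
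$$
which contradicts \eqref{lower}.

\noindent{\bf Step 6: conclusion.}
Put $a_*=C_3\mu^2$, so that $1/p\le a_*\le r_0$ when $\mu_0$ is small. By Step~5,
\eqref{outside} and \eqref{average},
$$
n(\tau)\le a_*^{3/2}\int_0^1m(s,a_*)\,ds+p^{-2}\le C\mu\,a_*^3+p^{-2}\le C\mu^7.
\qedhere
$$
\end{proof}

\subsection{A lower bound at all scales}

\begin{lem}\label{gap}
There is $c_2>0$ such that
\begin{equation}\label{slow}
\mu(\tau')\le4\mu(\tau)\qquad\text{whenever}\quad
0<\tau\le\tau'\le\min\big\{1,\ \tau e^{c_2/\sqrt{\mu(\tau)}}\big\}.
\end{equation}
Moreover $\mu(\tau)\ge c\,p^{-1/7}$ for all $\tau\in(0,1]$.
\end{lem}

\begin{proof}
By Lemmas~\ref{diffineq} and \ref{negative},
\begin{equation}\label{ODE}
\tau\mu'(\tau)\le-\alpha\big(k_p-\phi(\tau)\big)+p^{-2}+C\tau
+C\!\!\sum_{j\ge0,\ 2^j\tau\le1}\!\!2^{-j}\mu(2^j\tau)^7.
\end{equation}
By \eqref{phiequiv} we have $\mu(\tau')\le C(\tau'/\tau)^{1/2+\alpha}\mu(\tau)$
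for $\tau\le\tau'\le1$. Since $d(0,r)=\omega(r)$ for $r\ge1$, we also have
$\mu(1)\ge c_3$ for some $c_3\in(0,1)$. Consequently
$$
\tau\le C\mu(\tau)^{3/2}\qquad\text{and}\qquad
\mu(2^j\tau)^7\le C\mu(2^j\tau)^{3/2}\le C\,2^{4j/5}\mu(\tau)^{3/2}.
$$
As $\alpha\le\nu^{3/2}$, \eqref{ODE} gives $\tau\mu'\le C\mu^{3/2}$. Integrating,
$$
\mu(\tau')^{-1/2}\ge\mu(\tau)^{-1/2}-C\log(\tau'/\tau),
$$
and \eqref{slow} follows.

Now let $\mu=\mu(\tau)<c_3/4$. By \eqref{slow} we must have
$\tau<e^{-c_2/\sqrt\mu}\le C\mu^7$. In the sum in \eqref{ODE}, the terms with
$2^j\le e^{c_2/\sqrt\mu}$ add up to at most $C\mu^7$, again by \eqref{slow}. The
remaining ones add up to at most $Ce^{-c_2/\sqrt\mu}\le C\mu^7$. Hence
$$
\tau\mu'(\tau)\le-\frac\alpha2+C\mu(\tau)^7.
$$
Thus, for a suitable $c$, we have $\mu'<0$ at every point where $\mu<cp^{-1/7}$.
If there were such a point, $\mu$ would stay below $cp^{-1/7}$ from there up to
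$\tau=1$. This contradicts $\mu(1)\ge c_3$.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{barrier}]
We claim that $\overline d(0,r)>4\delta\omega(r)$ for $0<r\le1$. Suppose that
this fails at some $r$. By \eqref{interp} and \eqref{param},
$$
\int_0^rd(0,\rho)\rho^{-1/2}d\rho\le C\nu\,r^{1/2-\alpha}.
$$
Let $\tau\le r$ and $0<\gamma\le1$. We write \eqref{phiequiv} for
$\phi(\gamma\tau)$ and split the integral at $\tau$. We get, with $C_4\ge1$,
\begin{equation}\label{decay}
\mu(\gamma\tau)\le C_4\gamma^{1/2}\mu(\tau)
+C_4\,\nu\Big(\frac r{\gamma\tau}\Big)^{1/2}.
\end{equation}
Fix absolute constants $\gamma_1,\gamma_2\in(0,1)$ and $\mu_1>0$ such that
$$
C_4\gamma_1^{1/2}=\tfrac18,\qquad e^{c_2/\sqrt{\mu_1}}=1/\gamma_1,\qquad
3C_4(\gamma_1\gamma_2)^{1/2}\le\mu_1/2.
$$
By \eqref{decay} with $\tau=r$ and $\gamma=\gamma_1\gamma_2$ we have
$\mu(\gamma_1\gamma_2r)\le\mu_1$ for large $p$. We can therefore apply
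\eqref{slow}, and then \eqref{decay} with $\tau=\gamma_2r$ and $\gamma=\gamma_1$.
This gives
$$
\mu(\gamma_2r)\le4\mu(\gamma_1\gamma_2r)\le\tfrac12\mu(\gamma_2r)+C\nu.
$$
Hence $\mu(\gamma_2r)\le C\nu$. Since $\nu=o(p^{-1/7})$, this contradicts
Lemma~\ref{gap}, and the claim is proved.

By \eqref{main}, Lemma~\ref{farfield} and the claim, for $s=0$ and $r\le1$,
$$
2v\le\omega+\overline\omega-\overline d+\eta\,\omega
\le(2+\alpha+\eta-4\delta)\,\omega\le(2-3\delta)\,\omega.
$$
For $r>1$ we have $v=0$. The same argument applies to $-u$.
\end{proof}

\section{Blow--up}\label{section6}

\begin{proof}[\bf Proof of Theorem~\ref{theorem1}]
By property (i) in Subsection~\ref{classical} it is enough to find $\theta$ with
$T_{\max}\le1$. Suppose that $T_{\max}>1$ for all $\theta\in[0,1]$. For large $p$
the corresponding solutions, multiplied by $(p/3)^\alpha$, satisfy \eqref{2} and
\eqref{data}. By property (ii) the function
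$$
\mathcal A(\theta)=\max_{0\le r\le1}r^\alpha|v_\theta(0,r)|
$$
is continuous, and $\mathcal A(0)=0$. By Proposition~\ref{barrier} it takes no
value in $(1-\frac32\delta,1-\delta]$. Hence $\mathcal A(1)\le1-\delta$.

From now on $\theta=1$. The cone $s=0$ is transparent, so by \eqref{g3}
\begin{equation}\label{Hsmall}
|H(0,1)|\le\eta.
\end{equation}
Consider
$$
G(s)=\int_0^{1-s}w(s,r)\,r^{1/2}dr.
$$
For $t+|x|\le1-2\eps$ the solution does not depend on $x$. There $v=w=V(t)$,
where $V'=-g(V)$ and $\frac12\le V(0)\le\frac35$. Thus $V\ge\frac9{20}$ on
$[0,1]$, and $G(2\eps)\ge\frac14$. Since $w_s=v_r$, and $v=w$ at $t=0$,
Lemma~\ref{maxprinciple} gives
$$
|G'(s)|=\frac12\Big|\int_0^{1-s}vr^{-1/2}dr\Big|\le4.
$$
Hence $G(0)\ge\frac14-8\eps>\frac16$. At the point $(s,r)=(0,1)$ we have $v=w=0$,
so \eqref{main} gives $H(0,1)=-\frac32G(0)<-\frac14$. This contradicts
\eqref{Hsmall}.
\end{proof}

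\begin{proof}[\bf Proof of Theorem~\ref{theorem2}]
Let $\varphi\in\mathcal X$ be a datum given by Theorem~\ref{theorem1}, with
solution $U$ and lifespan $T\le1$. If $N=4$ we take $u=U$. If $N\ge5$ we add
variables in the usual way, as for instance in \cite{SWZ}. Write
$x=(x',x'')\in\R^4\times\R^{N-4}$ and choose $\chi\in C^\infty_c(\R^{N-4})$ with
$\chi=1$ for $|x''|\le2$. Let $u$ be the solution with data
$(0,\varphi(x')\chi(x''))$. By property (iii) we have $u(t,x',0)=U(t,x')$ as long
as both solutions exist. Hence $T_{\max}\le T$, and $u$ satisfies \eqref{blowup}
by property (i).

Since $p$ is odd, $u$ is smooth for $t<T_{\max}$. Its support stays in a fixed
ball. We now apply the scaling \eqref{scaling} with $\lambda$ large, followed by
a translation. This moves the support into a compact subset of $\Omega$, shortens
the lifespan, and multiplies $\|u_1\|_{H^1}$ by at most
$\lambda^{\alpha+1-N/2}$. This factor tends to $0$ as $\lambda\to\infty$.
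\end{proof}

\appendix
\section{The contribution of the transparent sector}\label{appendixA}

We prove here the expansion used in Lemma~\ref{diffineq}. We keep its notation
and assume \eqref{transparent}.

\begin{lem}\label{appendixlemma}
There are real numbers $\beta_3,\beta_4$, independent of $\tau$, such that
$$
\Big|\iint_{\mathcal T\cap\mathcal F}r^{3/2}fE_{\tau\tau}\,dr\,ds
-\beta_3\tau^{-5/2}-\beta_4\tau^{-3/2}\Big|\le p^{-2}\tau^{-1-\alpha}
\qquad\text{for }0<\tau\le1.
$$
\end{lem}

\begin{proof}
We use the variables $(s,\xi)$, in which $L=\partial_s$. Since $f=0$ for
$\xi\ge1-\eps/2$, the integral equals $\int_0^1Q(\tau,\xi)\,d\xi$, where
$$
Q=\int_0^{\kappa\xi}\Phi\,E_{\tau\tau}\,ds,\qquad\Phi=r^{3/2}f.
$$
By Lemma~\ref{farfield} we have $|\partial_s^j\Phi|\le C\eta\,\xi^{2-j-\alpha}$
for $j=0,1,2$. We write
$$
Q=\frac{15}4\frac{S_{7/2}}{(\tau+2\xi)^{3/2}}
+\frac92\frac{S_{5/2}}{(\tau+2\xi)^{5/2}}
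+\frac{15}4\frac{S_{3/2}}{(\tau+2\xi)^{7/2}},\qquad
S_\gamma=\int_0^{\kappa\xi}\frac{\Phi\,ds}{(\tau+s)^\gamma}.
$$

Let first $\xi\ge\tau$, and put $e=\eta\,\kappa^{-5/2}\tau^{-1/2}\xi^{-\alpha}$.
Integrating by parts twice in $S_{7/2}$ and once in $S_{5/2}$ we get
\begin{gather*}
S_{7/2}=\tfrac25\Phi(0,\xi)\tau^{-5/2}+\tfrac4{15}\Phi_s(0,\xi)\tau^{-3/2}+O(e),\\
S_{5/2}=\tfrac23\Phi(0,\xi)\tau^{-3/2}+O(e\xi),\qquad S_{3/2}=O(e\xi^2).
\end{gather*}
Expanding the powers of $\tau+2\xi$ in $\tau/\xi$ we obtain
\begin{equation}\label{Qexp}
Q=Q_3(\xi)\tau^{-5/2}+Q_4(\xi)\tau^{-3/2}+O(e\,\xi^{-3/2}),
\end{equation}
where $Q_3$ and $Q_4$ are defined for all $\xi\in(0,1]$, do not depend on $\tau$,
and satisfy $|Q_3|\le C\eta\,\xi^{1/2-\alpha}$ and
$|Q_4|\le C\eta\,\xi^{-1/2-\alpha}$. The integral over $[\tau,1]$ of the
remainder in \eqref{Qexp} is $O(\eta\kappa^{-5/2}\tau^{-1-\alpha})$.

For $\xi\le\tau$ we have $|Q|\le C\eta\,\xi^{3-\alpha}\tau^{-5}$. Hence
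$$
\int_0^\tau\Big(|Q|+|Q_3|\tau^{-5/2}+|Q_4|\tau^{-3/2}\Big)d\xi
\le C\eta\,\tau^{-1-\alpha}.
$$
Since $C\eta\kappa^{-5/2}\le p^{-2}$, the lemma follows with
$\beta_3=\int_0^1Q_3\,d\xi$ and $\beta_4=\int_0^1Q_4\,d\xi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CIP} M.~Cadiot, A.~D. Ionescu, and S.~Palasek, \emph{Finite-time blow-up
for the real-valued defocusing energy-supercritical NLW}, preprint (2026),
arXiv:2610.06678.

\bibitem{CR} R.~Carles and J.~Rauch, \emph{Focusing of spherical nonlinear pulses
in $\R^{1+3}$, II. Nonlinear caustic}, Rev. Mat. Iberoamericana \textbf{20}
(2004), 815--864.

\bibitem{Chr} D.~Christodoulou, \emph{The problem of a self-gravitating scalar
field}, Comm. Math. Phys. \textbf{105} (1986), 337--361.

\bibitem{Haraux} A.~Haraux, \emph{$L^p$ estimates of solutions to some non-linear
wave equations in one space dimension}, Int. J. Math. Model. Numer. Optim.
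\textbf{1} (2009), 146--154.

\bibitem{Hormander} L.~H\"ormander, \emph{Lectures on nonlinear hyperbolic
differential equations}, Math\'ematiques \& Applications, vol.~26, Springer,
Berlin, 1997.

\bibitem{JRA} K.~H. Johansson, A.~Rantzer, and K.~J. \AA str\"om, \emph{Fast
switches in relay feedback systems}, Automatica \textbf{35} (1999), 539--552.

\bibitem{JMR} J.-L. Joly, G.~M\'etivier, and J.~Rauch, \emph{Nonlinear hyperbolic
smoothing at a focal point}, S\'eminaire \'Equations aux D\'eriv\'ees Partielles,
\'Ecole Polytechnique (1998--1999), Exp. no.~5, 11~pp.

\bibitem{LS} J.-L. Lions and W.~A. Strauss, \emph{Some non-linear evolution
equations}, Bull. Soc. Math. France \textbf{93} (1965), 43--96.

\bibitem{SWZ} F.~Shao, D.~Wei, and Z.~Zhang, \emph{On blow-up for the
supercritical defocusing nonlinear scalar wave equation}, preprint (2026),
arXiv:2610.19757.

\bibitem{Tao} T.~Tao, \emph{Finite-time blowup for a supercritical defocusing
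nonlinear wave system}, Anal. PDE \textbf{9} (2016), 1999--2030.

\bibitem{TUY} G.~Todorova, D.~U\u{g}urlu, and B.~Yordanov, \emph{Regularity and
scattering for the wave equation with a critical nonlinear damping}, J. Math.
Soc. Japan \textbf{61} (2009), 625--649.

\bibitem{WY} K.~Wakasa and B.~Yordanov, \emph{Global regularity for supercritical
nonlinear dissipative wave equations in 3D}, Nonlinear Anal. \textbf{152} (2017),
183--195; arXiv:1606.06886.

\end{thebibliography}

\end{document}
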